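# Integer superharmonic matrices on the honeycomb and on all one-face lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levine, Pegden and Smart proved that the quadratic growths of integer superharmonic functions on $\mathbb Z^2$ are described by an Apollonian circle packing. We determine these growths for every doubly periodic plane graph with one face per period, and for every background with the same period. The family includes the square, honeycomb and Lieb lattices. One arithmetic formula covers all cases, and it gives either a dense circle packing or a half-space. As an application we find Abelian sandpiles whose limit shape is exactly a disc. The existence half of the theorem holds in every dimension.

## 1. Results

### 1.1 Setting and previous work

Let $G$ be a connected, locally finite graph on which a lattice $N\subset\mathbb R^d$ acts freely with finitely many orbits. Place the vertices in $\mathbb R^d$ equivariantly, with each vertex at the average of its neighbours. We use the same letter for a vertex and its position. Fix an inner product and write
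$$\Delta g(x)=\sum_{y\sim x}(g(y)-g(x)),\qquad q_A(x)=\tfrac12\langle Ax,x\rangle .$$
"Symmetric" means self-adjoint, and symmetric maps carry the semidefinite order.

For an $N$-periodic $\eta:G\to\mathbb Z$, let $\Gamma(G,\eta)$ be the set of symmetric $A$ for which some $g:G\to\mathbb Z$ satisfies
$$\Delta g\le\eta,\qquad g(x)=q_A(x)+o(|x|^2).$$
Pegden and Smart [PS] showed that on $\mathbb Z^d$ this set governs the scaling limit of the Abelian sandpile.

Levine, Pegden and Smart [LPS2] determined $\Gamma$ for $\mathbb Z^2$ and posed the problem for other periodic graphs. Bou-Rabee [B] solved the analogous problem for one directed graph, the $F$-lattice. Both proofs are long recursive constructions tailored to the graph. These are the two known cases recorded in [BCD], and I know of no later one. Other lattices have been studied numerically [LPS1, B].

### 1.2 The main theorem

Let $N=\{v\in\mathbb Z^3:v_1+v_2+v_3=0\}$ and let $V$ be its real span. The honeycomb $H$ has black vertices $N$ and white vertices $N+\mathbf e_1$. An edge of *type* $i$ joins a black vertex $x$ to $x+\mathbf e_i$.

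Fix integers $\ell_1,\ell_2\ge1$ and $\ell_3\ge0$. Let $G_\ell$ be obtained by replacing each edge of type $i$ by a path of $\ell_i$ edges, contracting it if $\ell_i=0$. The triples $(1,1,0)$, $(1,1,1)$ and $(2,2,0)$ give $\mathbb Z^2$, the honeycomb and the Lieb lattice. A one-face graph on the torus without leaves is a subdivided theta graph or figure eight. So, apart from pendant trees, which play no role, the $G_\ell$ are all the periodic plane graphs with one face per period.

Give $V$ the inner product $\langle v,w\rangle=\sum\ell_iv_iw_i$. Define a projection $\pi:\mathbb R^3\to V$ by
$$\langle\pi x,a\rangle=\sum\ell_ix_ia_i\qquad(a\in V).$$
Place each vertex $x$ of $H$ at $\pi x$ and subdivide the edges evenly. A linear map of $V$ is *integral* if it preserves $N$, and *rational* if a nonzero integer multiple of it is integral.

Let $k$ be the sum of $\eta$ over one period, and put $\mu=k-1$. Let $\mathcal B$ be the set of symmetric $B$ such that, for some integer $c\ge1$,
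$$\operatorname{tr}B=\mu+\frac1c,\qquad cB\text{ is integral},\qquad c\det B\in\mathbb Z. \tag{1}$$

The set $\Pi=\{z\text{ symmetric}:\operatorname{tr}z=\mu\}$ is a Euclidean plane with distance $\sqrt{-\det(z-z')}$. If $\operatorname{tr}A>\mu$, then $D(A)=\{z\in\Pi:z<A\}$ is an open disc of radius $(\operatorname{tr}A-\mu)/2$. For two such maps, $A\le B$ if and only if $D(A)\subset D(B)$.

**Theorem A.** *For every $\ell$ and $\eta$,*
$$\Gamma(G_\ell,\eta)=\{A:\operatorname{tr}A\le\mu\}\ \cup\ \bigcup_{B\in\mathcal B}\{A:A\le B\}.$$
*Each such growth is attained with error $O(1+|x|)$. Moreover:*

1. *If $k$ is the trace of an integral symmetric map, the maximal discs among the $D(B)$, $B\in\mathcal B$, are disjoint and have dense union in $\Pi$.*
2. *Otherwise $\mathcal B$ is empty and $\Gamma$ is a half-space.*

**The square lattice.** The case $\ell=(1,1,0)$, $\eta\equiv1$ is the setting of [LPS2, Theorem 1.1]. Comparing the two statements shows that our maximal discs form their Apollonian band packing. Our proof does not use their theorem.

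**The honeycomb.** Identify $N$ with $\mathbb Z[\zeta]$, $\zeta=e^{2\pi i/3}$, by a similarity. The symmetric maps are $v\mapsto\alpha v+\beta\bar v$ with $\alpha$ real. Such a map has trace $2\alpha$ and determinant $\alpha^2-|\beta|^2$. It is integral exactly when $\alpha\in\mathbb Z$ and $\beta\in\mathbb Z[\zeta]$. For even $k$, and in particular for every constant $\eta$, the discs in the $\beta$-plane are therefore
$$\Big|\beta-\frac pc\Big|<\frac1{2c},\qquad c\text{ odd},\quad p\in\mathbb Z[\zeta],\quad 4|p|^2\equiv1\pmod c .$$
The largest ones form the hexagonal packing by equal discs. For odd $k$ there are no discs at all.

**Infinitely many packings.** For $\ell=(1,n,0)$, the centres of the largest discs form a copy of $\mathbb Z[\sqrt{-n}]$. These packings are therefore pairwise non-similar.

### 1.3 A round sandpile

In the sandpile on the honeycomb, a vertex with at least three chips topples by sending one chip to each neighbour.

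**Theorem B.** *Take the regular honeycomb with unit edges. Put $h_1$ chips on each black vertex and $h_2$ on each white vertex, where $h_1,h_2\le1$ are integers with odd sum, for example $1$ and $0$. Add $n$ chips at one vertex and stabilize. Let*
$$r^2=\frac{3\sqrt3}{2\pi(3-h_1-h_2)} .$$
*For every $\varepsilon>0$ and all large $n$, every vertex within distance $(r-\varepsilon)\sqrt n$ of the source topples, and no vertex beyond distance $(r+\varepsilon)\sqrt n$ does.*

In contrast, on $\mathbb Z^2$ with a constant background $h\le2$, Kalinin [K] proved that no limit shape is a disc. There the shapes become round only as $h\to-\infty$ [LP].

### 1.4 Existence in every dimension

For a general periodic graph $G$ with edge set $E$, put
$$N'=\{a:\langle a,y-x\rangle\in\mathbb Z\text{ for all }xy\in E\},\qquad \tau(B)=\sum_{x\in G/N}\Delta q_B(x),$$
$$\mu=\sum_{x\in G/N}\eta(x)-|E/N|+|G/N| .$$
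The edge vectors solve a rational linear system, so $N'$ is a full-rank lattice. Let $c(B)$ be the index of $L_B=\{v\in N:Bv\in N'\}$ in $N$.

**Theorem C.** *Suppose the edges at some vertex span $\mathbb R^d$. If $B$ is symmetric, $c(B)<\infty$ and*
$$c(B)\,(\tau(B)-\mu)\le d-1,$$
*then $B\in\Gamma(G,\eta)$.*

On $\mathbb Z^d$ with $\eta=0$ the condition is $c(B)(\operatorname{tr}B+d-1)\le d-1$. The example $\operatorname{diag}(1,0,\dots,0)$ shows that the right side cannot be raised to $d$. For $d\ge3$, and for plane graphs with several faces per period such as the triangular lattice, we prove only this inclusion.

### 1.5 Method and credits

Theorem C follows from a fixed point argument. For the converse in Theorem A, a superharmonic function forces a "tight" cycle in an auxiliary flow. Averaging an index over the translates of this cycle gives a quadratic polynomial on $\Pi$. An area bound forces its discriminant to be $1$, which yields (1).

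Lemma 1 adapts the compactness argument of [LPS2, §3]. Section 3 uses Dhar's burning argument [D], as in the theory of reduced divisors [BN]. The cycle reversal in Lemma 4 is familiar from [P], and Lemma 6 is a discrete Poincaré–Hopf formula. Section 8 follows the viscosity method of [PS]. The form of (1) was suggested by an analogy with semi-homogeneous sheaves on abelian surfaces [YY], but no algebraic geometry is used. Related arithmetic packings are studied in [S, RS].

## 2. Rounding and growth

In Sections 2 and 3, $G$ is a general periodic graph. For real-valued $\varphi$ put
$$\hat\Delta\varphi(x)=\sum_{y\sim x}\lceil\varphi(y)-\varphi(x)\rceil .$$
Call $\varphi$ *admissible at $x$* if $\hat\Delta\varphi(x)\le\eta(x)$, and *admissible* if this holds everywhere.

We have $\Delta\varphi\le\hat\Delta\varphi$, with equality for integer-valued $\varphi$. Also $\Delta\lfloor\varphi\rfloor\le\hat\Delta\varphi$. Admissibility at a vertex is preserved by minima, by pointwise limits, and by adding constants or functions $\langle a,\cdot\rangle$ with $a\in N'$.

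**Lemma 1.** *The set $\Gamma$ is closed and downward closed. Each $A\in\Gamma$ is attained with error $O(1+|x|)$.*

*Proof.* Let $\Gamma^*$ be the closure of the set of $A$ for which some admissible $\varphi$ has $\varphi-q_A\to+\infty$. This set is closed, is downward closed, and contains $\Gamma$. It suffices to attain each $A\in\Gamma^*$ with error $O(1+|x|)$.

Take $A_j\to A$ and admissible $\varphi_j$ with $\varphi_j-q_{A_j}\to\infty$. Translate a minimum point of this difference into a fixed fundamental domain. After subtracting an affine function with slope in $N'$, we may assume that
$$u_j=\varphi_j-q_{A_j}-\langle b_j,\cdot\rangle\ge0,$$
where the $b_j$ are bounded and $u_j$ vanishes somewhere in the fundamental domain. Since $\Delta u_j\le C$, we have $u_j(y)\le\deg(x)u_j(x)+C$ for $y\sim x$. So the $u_j$ are locally bounded. A subsequential limit of the $\varphi_j$ is an admissible function $\varphi\ge q_A-C|x|$.

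For $v\in N$ choose $a_v\in N'$ within bounded distance of $Av$, and set
$$\varphi_v(x)=\varphi(x-v)+\langle a_v,x-v\rangle+q_A(v)+C'|v|.$$
If $C'$ is large, then $\varphi_v(x)\ge q_A(x)-C'|x-v|+C'|v|\ge q_A(x)-C'|x|$. When $x-v$ lies in the fundamental domain, $\varphi_v(x)\le q_A(x)+O(1+|x|)$. Hence $g=\lfloor\inf_v\varphi_v\rfloor$ works. ∎

## 3. Proof of Theorem C

Put the spanning vertex $p$ at the origin. Let $y_1,\dots,y_m$ be its neighbours, with $y_1,\dots,y_d$ linearly independent. Write $L=L_B$ and $c=c(B)$.

For $b\in\mathbb R^d$, let $\mathcal F_b$ be the set of functions
$$\varphi=q_B+\langle b,\cdot\rangle+u,\qquad u\ \ L\text{-periodic},\quad u(p)=0,$$
that are admissible outside $p+L$. Since $BL\subset N'$, both $\hat\Delta\varphi$ and the increments of $\varphi$ modulo $1$ are $L$-periodic. So we may work on the finite multigraph $G/L$.

Solving $\Delta\varphi=\eta-\deg$ away from $p$ shows that $\mathcal F_b$ is nonempty. Every member has $\Delta u\le C$ away from $p$, so $u\ge-C'$ by the minimum principle, uniformly in $b$. Since $\mathcal F_b$ is closed under minima and limits, it has a least element $\varphi_b$. We will find $b$ for which $\varphi_b$ is also admissible at $p$. Then $\lfloor\varphi_b\rfloor$ proves the theorem.

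**Step 1: $\hat\Delta\varphi_b(p)\le\eta(p)+d$ for every $b$.**

Call an edge of $G/L$ *whole* if $\varphi_b$ has an integer increment along it. Let $W$ be the number of whole edges. Since $\lceil t\rceil+\lceil-t\rceil=1$ for $t\notin\mathbb Z$,
$$\sum_{G/L}\hat\Delta\varphi_b=c\,\tau(B)+|E/L|-W. \tag{2}$$

Let $S$ be a nonempty set of vertices of $G/L$ not containing $p$. Lowering $\varphi_b$ slightly on $S$ must destroy admissibility at some $x\in S$. For this $x$,
$$\hat\Delta\varphi_b(x)+\#\{\text{whole edges from }x\text{ to }S^c\}\ge\eta(x)+1.$$
Start with all vertices other than $p$ and remove such vertices one at a time. Each whole edge is counted at most once, so
$$\sum_{x\ne p}(\hat\Delta\varphi_b-\eta)(x)\ge|G/L|-1-W.$$
Together with (2), this gives $(\hat\Delta\varphi_b-\eta)(p)\le c(\tau(B)-\mu)+1\le d$.

**Step 2: choosing $b$.**

Let $S(b)$ be the set of $s\in\mathbb Z^m$ such that $\sum s_j=\eta(p)+d$ and some $\varphi\in\mathcal F_b$ has $\varphi(y_j)\le s_j$ for all $j$. It is nonempty by Step 1.

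We have $s_j\ge\langle b,y_j\rangle-C$ and $\sum y_j=0$. Hence $|s_j-\langle b,y_j\rangle|$ is bounded uniformly in $b$.

For fixed $s$, the set $\{b:s\in S(b)\}$ is closed. Indeed, the corresponding functions $u$ satisfy $\Delta u\le C$ everywhere, $\sum_{G/L}\Delta u=0$ and $u(p)=0$. They are therefore bounded, and we can pass to limits.

Identify $b$ with $(\langle b,y_j\rangle)_{j\le d}$, and fix $\theta\in(1-1/d,1)$. The correspondence
$$b\mapsto\{b+(\theta,\dots,\theta)-(t_1,\dots,t_d):t\in\operatorname{conv}S(b)\}$$
has closed graph and nonempty convex values in a fixed ball. By Kakutani's fixed point theorem there are $b$ and $t\in\operatorname{conv}S(b)$ with $t_1=\dots=t_d=\theta$.

The fractional parts of the $t_j$ sum to more than $d-1$, so $\sum\lfloor t_j\rfloor\le\eta(p)$. By minimality of $\varphi_b$, we have $\lceil\varphi_b(y_j)\rceil\le s_j$ for every $s\in S(b)$. Hence $\lceil\varphi_b(y_j)\rceil\le\lfloor t_j\rfloor$. Summing over $j$ gives $\hat\Delta\varphi_b(p)\le\eta(p)$. ∎

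## 4. The discs, and the inclusion $\supset$ in Theorem A

From now on $G=G_\ell$. The increment of $\langle a,\cdot\rangle$ along each edge of a type $i$ path is $a_i$. It follows that the placement is harmonic, that $N'=N$, and that
$$\tau(B)=\sum_i(B\pi\mathbf e_i)_i=\operatorname{tr}B.$$
Also $|E/N|-|G/N|=1$, so the two definitions of $\mu$ agree.

Theorem C and Lemma 1 show that $\Gamma$ contains $\{\operatorname{tr}A\le\mu\}$. Now let $B$ satisfy (1). We have $N/L_B\cong(N+BN)/N$. In a basis of $N$, the covolume $1/c(B)$ of $N+BN$ generates the same additive group as the $2\times2$ minors of $(I\mid B)$. These minors lie in $\frac1c\mathbb Z$, so $c(B)\le c$. Theorem C gives $B\in\Gamma$, and Lemma 1 gives $A\in\Gamma$ for all $A\le B$.

**Lemma 2.** *Any two discs $D(B)$, $B\in\mathcal B$, are nested or disjoint. Each lies in a maximal one, and rational points are dense on its boundary. Assertions 1 and 2 of Theorem A hold.*

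*Proof.* Let $B,B'\in\mathcal B$ give discs of radii $r=1/(2c)$ and $r'=1/(2c')$, with centres at distance $s$. Then $\det(B-B')=(r-r')^2-s^2$. If $|r-r'|<s<r+r'$, then
$$-1<cc'\det(B-B')<0.$$
This is impossible, because expanding the determinant and using (1) shows that the middle term is an integer. Maximal discs exist because the radii lie in $\{1/2,1/4,1/6,\dots\}$. The boundary of $D(B)$ consists of the maps $B-P/c$ with $P$ an orthogonal projection onto a line, and rational lines give rational points.

Since $\operatorname{tr}I=2$, the traces of integral symmetric maps form $\mathbb Z$ or $2\mathbb Z$. If $k$ is not such a trace, then all traces are even and so is $\mu$. Then $\operatorname{tr}(cB)=c\mu+1$ is impossible, which proves assertion 2.

If $k$ is such a trace, then $\mathcal B$ has an element $B$ with $c=1$. Let $z\in\Pi$ be rational and outside $\overline{D(B)}$. Then $Y=(B-z)^{-1}$ has negative trace. Choose a nonzero rational symmetric traceless map $X$, and put
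$$Y_j=Y+jX,\qquad B_j=z+Y_j^{-1},\qquad c_j=\frac{\det Y_j}{\operatorname{tr}Y}.$$
Then $\operatorname{tr}B_j=\mu+1/c_j$. As $j\to\infty$, we have $c_j\to+\infty$ and $B_j\to z$. The three quantities
$$c_j,\qquad c_jB_j=c_jz+\frac{\operatorname{adj}Y_j}{\operatorname{tr}Y},\qquad c_j\det B_j=\frac{\det(zY_j+I)}{\operatorname{tr}Y}$$
are polynomials in $j$ with rational coefficients, and they are integral at $j=0$. So $B_j\in\mathcal B$ for all large, sufficiently divisible $j$. The discs therefore accumulate at $z$, which proves assertion 1. ∎

## 5. States and tight cycles

A *flow* is a real antisymmetric function on oriented edges. Its divergence at a vertex is the total outflow. We write $\nabla\varphi(e)$ for the increment of $\varphi$ along $e$.

### 5.1 Normalizing the background

If $\eta$ and $\eta'$ have the same sum over a period, then $\eta-\eta'$ is the divergence of an $N$-periodic integer flow. Each face boundary traverses each edge orbit once in each direction. So this flow is the gradient of an integer function of size $O(1+|x|)$, and subtracting that function from $g$ replaces $\eta$ by $\eta'$.

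We may therefore assume that $\eta=k$ at black vertices and $\eta=0$ elsewhere. If $\ell_3=0$, the contracted vertices of $G$ carry $k$.

### 5.2 Definitions

We now work on $H$, and an edge $e$ of type $i$ has weight $\ell_e=\ell_i$. For topological notions, draw $H$ as a regular honeycomb in $V$ using the standard orthogonal projection of $\mathbb R^3$, and orient $V$. Cycles are simple and oriented, and are identified with their unit flows.

For a flow $y$ and a vertex $x$, let $y(x)\in\mathbb R^3$ list by type the values of $y$ on the three edges at $x$, each oriented from black to white. If $y$ is divergence-free, then $y(x)\in V$. Each $a\in V$ defines a *constant* flow with $a(x)=a$, and $\ell a=\nabla\langle a,\cdot\rangle$.

A *state* is a flow $\psi$ with values in $\mathbb Z+\frac12$ and divergence $\eta-\frac12$. A *potential* for $\psi$ is a real function $\varphi$ such that
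$$\nabla\varphi(e)\ge\ell_e\big(\psi(e)-\tfrac12\big)\quad\text{for every oriented edge }e. \tag{3}$$
Applying (3) to the reversed edge gives $\nabla\varphi(e)\le\ell_e(\psi(e)+\frac12)$. An oriented edge is *tight* if equality holds in (3). A path or cycle is tight if all its edges are.

For $v,a\in N$, the flow $\psi^v+a$, where $\psi^v(e)=\psi(e+v)$, is a state with potential $\varphi(\cdot+v)+\langle a,\cdot\rangle$. Its tight edges are those of $\psi$ translated by $-v$.

**Lemma 3.** *Let $g:G\to\mathbb Z$ satisfy $\Delta g\le\eta$, and let $\varphi$ be a potential for a state $\psi$. Suppose $g-\varphi$ is constant on a finite nonempty set $M\subset H$ and strictly larger at the neighbours of $M$ outside $M$. Then there is a tight cycle. If $G=H$, it is enough that $\Delta g\le\eta$ on $M$.*

*Proof.* If $\ell_e>0$, let $\sigma(e)$ be the first increment of $g$ along the path replacing $e$. If $\ell_e=0$, choose $\sigma(e)=-\sigma(-e)$ so that the values of $\sigma$ leaving the black end sum to $k$. Since $g$ is concave along each path,
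$$\nabla g(e)\le\ell_e\sigma(e),\qquad\sigma(e)+\sigma(-e)\ge0,\qquad\sum_{e\text{ from }x}\sigma(e)\le\eta(x).$$

The integers $\psi(e)+\frac12$ on the edges leaving $x$ sum to $\eta(x)+1$. So one of these edges has $\sigma(e)\le\psi(e)-\frac12$, and then
$$\nabla g(e)\le\ell_e(\psi(e)-\tfrac12)\le\nabla\varphi(e).$$
If $x\in M$, this edge ends in $M$ and is tight. Following such edges gives an infinite walk in $M$. The walk never backtracks, because that would give $\sigma(e)+\sigma(-e)\le-1$. So it contains a cycle. ∎

### 5.3 States with prescribed growth

For any linear map $z$ of $V$, define a flow $\omega^0_z$ on black-to-white edges by
$$\omega^0_z(x,x+\mathbf e_i)=\big(z\pi(x+\tfrac12\mathbf e_i)\big)_i .$$
Its divergence is $\frac12\operatorname{tr}z$ everywhere, and $(\omega^0_z)^v=\omega^0_z+zv$.

When $\operatorname{tr}z=\mu$, let $\omega_z$ be obtained by adding $k/2$ on each black-to-white edge of type 1. Then $\operatorname{div}\omega_z=\eta-\frac12$. If $z$ is also symmetric, then
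$$\ell\,\omega_z=\nabla\big(q_z+\tfrac k2\ell_1x_1\big), \tag{4}$$
where $x_1$ is the first coordinate of a vertex in $\mathbb Z^3$.

A *$z$-state of period $L$* is a state $\psi$ such that $\psi-\omega_z$ is periodic under the finite-index sublattice $L\subset N$.

Such a state exists whenever $\operatorname{tr}z=\mu$ and $zL\subset N$, even if $z$ is not symmetric. To construct it, choose values in $\mathbb Z+\frac12$ on representatives of the edges modulo $L$, and extend by $\psi^v=\psi+zv$. The divergence of $\psi-\omega_z$ is periodic and integer-valued, with total zero. It can therefore be removed by subtracting a periodic integer flow.

**Lemma 4.** *For each rational $z\in\Pi$ there is a $z$-state of some period $L$, with a potential $\varphi=q_z+O(1+|x|)$, such that:*

(a) *every tight cycle is counterclockwise;*

(b) *there is a face $f_0$ such that no face in $f_0+L$ is enclosed by a tight cycle.*

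We call such a state *good*.

*Proof.* Take $L=L_z$. Choose $b\in V$ with $\langle b,v\rangle$ irrational for all nonzero $v\in L$, and put $\omega=\omega_z+b$.

Among the $z$-states of period $L$, minimize $\sum\ell_e(\psi(e)-\omega(e))^2$, summed over the edges of $H/L$. A minimizer exists because the values on edges of types 1 and 2 determine those on type 3.

Subtracting a cycle of $H/L$ cannot lower the sum. So each cycle has nonpositive total weight for the weights $\ell_e(\psi(e)-\omega(e)-\frac12)$. The same is true of a step followed by its reverse, and hence of every closed walk. Let $u(x)$ be the maximum weight of a walk from a fixed vertex to $x$ in $H/L$. By (4),
$$\varphi=q_z+\tfrac k2\ell_1x_1+\langle b,\cdot\rangle+u$$
is a potential for the minimizer. We keep this $\varphi$ and modify the state.

Let $K$ be the $L$-periodic graph of edges along which $\nabla\varphi$ is an integer. It contains the tight edges of every state with potential $\varphi$. Since $\varphi(x+v)-\varphi(x)$ is irrational for nonzero $v\in L$, each component of $K$ meets each $L$-orbit at most once. So the components have bounded size.

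If $K$ has no cycle, we are done. Otherwise take a cycle of $K$ enclosing the most faces, and let $f_0$ be a face outside it that shares an edge with it. No cycle of $K$ encloses $f_0$, since the outer boundary of the union of the two regions would enclose more faces. This proves (b).

If $C$ is a clockwise tight cycle, subtract from $\psi$ all the $L$-translates of $C$, which are disjoint. The result is again a $z$-state of period $L$ with potential $\varphi$, and there are finitely many such states. If repeating this operation returned to an earlier state, the indicator functions of all the regions enclosed along the way would sum to a constant. But that sum is zero at $f_0$ and positive somewhere. So the process stops, and then (a) holds. ∎

## 6. From a tight cycle to a disc

This section proves the key step.

**Proposition 5.** *Let $z\in\Pi$ be rational. If a good $z$-state has a tight cycle, then $z\in D(B)$ for some $B\in\mathcal B$.*

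Let $\psi$ be the good state and $\varphi$ its potential. Choose a tight cycle $\gamma$ enclosing the fewest faces. It is counterclockwise. Let $T$ be the closed region it bounds, and let $c$ be the number of faces in $T$.

A *chord* is a path through the interior of $T$ joining two vertices of $\gamma$. There is no tight cycle in $T$ enclosing fewer than $c$ faces. There is also no tight chord, because a tight chord and an arc of $\gamma$ would form such a cycle.

Put $\tilde\psi=\psi-\frac12\gamma$. Then $\ell\tilde\psi=\nabla\varphi$ on $\gamma$.

### 6.1 The index

Let $y$ be a divergence-free flow that is nonzero on every edge of $\gamma$. Orient its support in the direction of positive flow. A corner between two edges of the support is a *switch* if both edges point into the vertex or both point out of it.

Let $s_+$ and $s_-$ count the vertices at which the two edges of $\gamma$ form a switch and $\gamma$ turns left or right, respectively. At a left turn the third edge is outside $T$, and at a right turn it is inside. Define
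$$\iota(y)=1-\tfrac12(s_+-s_-).$$

*The number $\iota(y)$ is the winding number about $0$ of the closed polygon with vertices $y(x)$, $x\in\gamma$.* To see this, note that along the side corresponding to an edge $e$, the standard dot product with the edge vector of $e$ is the nonzero constant $y(e)$. At each vertex, rotate the tangent of $\gamma$ continuously through $\pm60^\circ$. The angle from the tangent to $y(x)$ crosses $90^\circ$ modulo $180^\circ$ exactly at the switches. It decreases at left turns and increases at right turns. The tangent makes one full turn, so the formula follows.

**Lemma 6.**

(a) *If $\iota(y)>0$, some component of $T\setminus\operatorname{supp}y$ is an open disc bounded by a cycle on which $y>0$.*

(b) *Suppose $T$ embeds in a torus $V/L'$ and $y$ is a divergence-free flow on $H/L'$, nonzero on $\gamma$. If $\iota(y)<0$, there is such a component outside $T$.*

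*Proof.* Let $S$ be $T$ in case (a), and the closure of its complement in case (b). Let $Y$ be the part of the support lying in $S$. It contains $\gamma$, and all its vertices have degree 2 or 3. If $t$ of them have degree 3, then $\chi(Y)=-t/2$.

Let $s_{\rm in}$ and $s_{\rm out}$ count the switches of $\gamma$ whose third edge is inside or outside $S$. At each of them the third edge carries flow. A vertex with three nonzero edges has exactly one switch, and a vertex with two has none. So the number of switches in $S$ is $t-s_{\rm in}+s_{\rm out}$.

For a component $R$ of $S\setminus Y$, let $s_R$ be its number of switches, which is even. Additivity of the Euler characteristic gives
$$\sum_R\big(\chi(R)-\tfrac12s_R\big)=\chi(S)+\tfrac12(s_{\rm in}-s_{\rm out}).$$
In case (a), $\chi(S)=1$ and the right side is $\iota(y)$. In case (b), $\chi(S)=-1$ and the right side is $-\iota(y)$.

A positive summand comes from a disc with no switch. Its boundary is a directed closed walk. The walk cannot use an edge twice, since it would do so in opposite directions. As degrees are at most 3, it is a cycle. ∎

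**Lemma 7.** *Let $\gamma^*$ be a vertex-disjoint union of $\psi$-tight cycles, and let $\xi$ be a state with potential $\varphi'$. Suppose $\xi-\psi+\frac12\gamma^*>0$ along a cycle $C$ of $H$. Then $C$ is $\xi$-tight and $\nabla\varphi'=\nabla\varphi$ on $C$. Every oriented edge of $C$ either belongs to $\gamma^*$ or has a $\psi$-tight reverse.*

*Proof.* Let $e$ be an oriented edge of $C$. If $e\in\gamma^*$, then $\xi(e)\ge\psi(e)$ and $e$ is $\psi$-tight. Otherwise $\xi(e)\ge\psi(e)+1$. In both cases
$$\nabla\varphi'(e)\ge\ell_e(\xi(e)-\tfrac12)\ge\nabla\varphi(e).$$
Both ends of this inequality sum to zero around $C$, so equality holds throughout. In the second case this forces $\nabla\varphi(e)=\ell_e(\psi(e)+\frac12)$, so $-e$ is $\psi$-tight. ∎

### 6.2 The average index is a quadratic polynomial

For a state $\xi$, define
$$F(\xi)=\sum_{a\in N}\iota(\xi+a-\tilde\psi).$$
This is the sum of the winding numbers of a single polygon about all points of $N$. In particular it is a finite sum of integers.

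**Lemma 8.** *There are an integral symmetric map $P$ and an integer $n$ with the following property. For every rational $z'$ of trace $\mu$ and every $z'$-state $\xi$ of period $L$, the average of $F(\xi^v)$ over $v\in N/L$ equals*
$$\rho(z')=c\det z'+\operatorname{tr}(Pz')+n .$$

*Proof.* Let $\wedge$ be the positive area form on $V$ for which $N$ has covolume 1. For a divergence-free flow $y$, the signed area of its polygon is the quadratic form
$$\mathcal A(y)=\tfrac12\sum_{(x,x')\in\gamma}y(x)\wedge y(x').$$
It is unchanged by adding a constant flow. It is the sum of the corresponding forms $\mathcal A_f$ over the $c$ faces $f$ of $T$.

*Step 1: $F(\xi)=\mathcal A(\xi-\tilde\psi)+\kappa$, where $\kappa$ does not depend on $\xi$.*

The lines $\{v_i\in\mathbb Z+\frac12\}$ cut $V$ into the trihexagonal tiling. Its hexagons have area $3/4$ and are centred at the points of $N$. Its triangles have area $1/8$. The polygon of $y=\xi-\tilde\psi$ runs along these lines.

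Let $W_6$ and $W_3$ be the sums of its winding numbers over hexagons and over triangles. Then
$$F(\xi)-\mathcal A(y)=\tfrac14W_6-\tfrac18W_3=\tfrac1{24}(6W_6-3W_3).$$
Each edge of the tiling separates a hexagon from a triangle. So $6W_6-3W_3$ is the number of steps of the polygon with a hexagon on the left, minus the number with a hexagon on the right.

Along a line these two cases alternate, and two steps make a primitive vector of $N$. The contribution of a side therefore depends only on its type and on its endpoints modulo $N$. But $y(x)\equiv\frac12\gamma(x)\pmod N$ for every $\xi$. This proves Step 1.

*Step 2: averaging.*

Write $\xi=\omega_{z'}+p$, with $p$ periodic and divergence-free. Then
$$F(\xi^v)=\mathcal A(\omega_{z'}-\tilde\psi+p^v)+\kappa.$$
The average of $p^v$ is a constant flow, so the cross term averages to zero. The average of $\mathcal A_f(p^v)$ is also zero, since the edge terms cancel in the sum over all faces of $H/L$. So the required average is
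$$\rho(z'):=\mathcal A(\omega_{z'}-\tilde\psi)+\kappa.$$
This is a quadratic polynomial on the affine space of all linear maps of trace $\mu$.

*Step 3: the quadratic part and integrality.*

For traceless $X$, the number $\mathcal A_f(\omega^0_X)$ is the same for all faces. Since $\omega^0_X(x)=X\pi x+O(1)$, its sum over a $j\times j$ block of faces is $j^2\det X+O(j)$. Thus $\mathcal A(\omega^0_X)=c\det X$, and $\rho(z')-c\det z'$ is affine.

If $z'$ is integral, there is a $z'$-state $\xi$ of period $N$, and $\rho(z')=F(\xi)\in\mathbb Z$. The traceless integral maps form a primitive sublattice of all integral maps, and the trace pairing on the latter is unimodular. Hence the affine function can be written as $\operatorname{tr}(Pz')+n$ with $P$ integral and $n\in\mathbb Z$.

*Step 4: $P$ is symmetric.*

With indices modulo 3, define $(Jv)_i=\ell_{i-1}v_{i-1}-\ell_{i+1}v_{i+1}$. Then $\langle Jv,v\rangle=0$, so $J$ spans the skew-adjoint maps of $V$.

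Move from a black vertex $x$ to $x+\mathbf e_i$. The $j$th coordinate of $\omega^0_J(x)$ changes by $(J(\mathbf e_i-\mathbf e_j))_j$. So the vector changes by $\ell_i(\mathbf e_{i+1}-\mathbf e_{i+2})$. Also $w\wedge(\mathbf e_{i+1}-\mathbf e_{i+2})=\pm w_i$ for $w\in V$, with a sign independent of $i$. Therefore
$$\frac{d}{dt}\Big|_{t=0}\mathcal A(y+t\omega^0_J)=\sum_{(x,x')\in\gamma}\frac{y(x)+y(x')}2\wedge\big(\omega^0_J(x')-\omega^0_J(x)\big)=\pm\sum_{e\in\gamma}\ell_e\,y(e).$$

For $y=\omega_z-\tilde\psi$ the last sum vanishes, by (4) and because $\ell\tilde\psi=\nabla\varphi$ on $\gamma$. So the derivative of $\rho$ at $z$ in the direction $J$ is zero. The same holds for $\det$, because $z$ is symmetric. Hence $\operatorname{tr}(PJ)=0$, which means that $P$ is symmetric. ∎

### 6.3 Two bounds

**Lemma 9.** $\rho(z)>0$.

*Proof.* We compute $\rho(z)$ from the state $\psi$ itself. The term with $v=a=0$ is $\iota(\frac12\gamma)=1$. So it suffices to show that $\iota(\xi-\tilde\psi)\ge0$ for each $\xi=\psi^v+a$.

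Choose a period $L'$ of $\psi$ for which $T$ embeds in $V/L'$. Let $\gamma^*$ be the union of the $L'$-translates of $\gamma$. The flow $y=\xi-\psi+\frac12\gamma^*$ is $L'$-periodic and agrees with $\xi-\tilde\psi$ on $\gamma$.

Suppose $\iota(y)<0$. Apply Lemma 6(b) and lift to the plane. We obtain a cycle $C$ with $y>0$ along it, bounding a region that lies outside all the $L'$-translates of $T$.

By Lemma 7, $C$ is $\xi$-tight, so it is counterclockwise. The region bounded by $C$ is thus on the left of each edge of $C$. Each edge of $\gamma^*$ has a translate of $T$ on its left. Hence no oriented edge of $C$ belongs to $\gamma^*$. By Lemma 7 again, the reverse of $C$ is a clockwise $\psi$-tight cycle. This contradicts Lemma 4(a). ∎

**Lemma 10.** *For every rational $z'\in\Pi$, we have $\rho(z')<1/c$.*

*Proof.* First let $\xi$ be any state with a potential $\varphi'$, and suppose $y=\xi-\tilde\psi$ has $\iota(y)>0$. Let $C\subset T$ be the cycle given by Lemma 6(a). By Lemma 7, the reverses of its edges in the interior of $T$ are $\psi$-tight. There is no $\psi$-tight chord and no smaller $\psi$-tight cycle, so $C=\pm\gamma$. The component bounded by $C$ is then the whole interior of $T$. We conclude that:

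* $\iota(y)=1$, and $\xi=\psi$ on the interior edges of $T$;
* one orientation of $\gamma$ is $\xi$-tight, and $\nabla\varphi'=\nabla\varphi$ on $\gamma$.

It follows that $T$ has no $\xi$-tight chord. Along such a chord, $\sum\ell_e(\psi(e)-\frac12)$ would equal the increment of $\varphi'$, and hence that of $\varphi$. By (3), the chord would be $\psi$-tight.

Now let $\xi$ be a good $z'$-state, and apply these conclusions to each $\xi^v+a$. Let $U$ be the periodic set of $v\in N$ such that $\iota(\xi^v+a-\tilde\psi)>0$ for some $a\in N$.

For each $v\in U$ this $a$ is unique. Indeed, the equality of potential increments on $\gamma$ determines $a$, since a cycle contains edges of all three types. Thus $F(\xi^v)\le1$ for $v\in U$, and $F(\xi^v)\le0$ otherwise. So $\rho(z')$ is at most the density of $U$.

For $v\in U$, the region $T+v$ is bounded by a $\xi$-tight cycle and has no $\xi$-tight chord. Two distinct such regions cannot share a face. Neither contains the other, so an overlap would make part of the boundary of one a tight chord of the other. By Lemma 4(b), these regions also miss a set of faces of positive density. Each has $c$ faces, so the density of $U$ is less than $1/c$. ∎

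### 6.4 Proof of Proposition 5

Completing the square in Lemma 8 gives
$$\rho(z')=c\det(z'-P/c)-\frac{\det P}{c}+n',\qquad n'=n+\mu\operatorname{tr}P\in\mathbb Z.$$
On $\Pi$, the maximum of $\rho$ is attained at the rational point where $z'-P/c$ is scalar. The maximum value is $\delta/(4c)$, where
$$\delta=(\operatorname{tr}P-\mu c)^2-4(\det P-cn').$$
Lemmas 9 and 10 give $0<\delta<4$. Since $\delta\equiv0$ or $1\pmod4$, we get $\delta=1$. In particular, $\operatorname{tr}P-\mu c$ is odd.

In Lemma 8 we may replace $(P,n)$ by $(P+jI,\,n-j\mu)$ for any integer $j$. So we may assume $\operatorname{tr}P=\mu c+1$. Then $\delta=1$ says that $\det P=cn'$. Therefore $B=P/c$ satisfies (1), and
$$\rho(z')=c\det(B-z').$$
By Lemma 9, $\det(B-z)>0$. Also $\operatorname{tr}(B-z)=1/c>0$. Hence $z<B$. ∎

## 7. End of the proof of Theorem A

Let $A\in\Gamma$ have $\operatorname{tr}A>\mu$, and let $g$ attain it. Let $z\in D(A)$ be rational, and let $\varphi$ be the potential of a good $z$-state. Then $g-\varphi\to+\infty$. Lemma 3, applied to the set of minimum points of $g-\varphi$ in $H$, gives a tight cycle. By Proposition 5, every rational point of $D(A)$ therefore lies in some disc $D(B)$ with $B\in\mathcal B$.

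Choose a maximal disc $D(B)$ that meets $D(A)$. Suppose $D(A)\not\subset D(B)$. Then $D(A)$ meets the boundary of $D(B)$, and by Lemma 2 it contains a rational point of that boundary. This point lies in some $D(B')$ with $B'\in\mathcal B$. The disc $D(B')$ meets $D(B)$ but is not contained in it. By Lemma 2 it strictly contains $D(B)$, contradicting maximality.

Hence $A\le B$. Together with Section 4 and Lemma 1, this proves Theorem A. ∎

## 8. Proof of Theorem B

Let $\eta$ be $2$ minus the background. Then $\eta\ge1$, $k$ is odd and $\mu=3-h_1-h_2$. Thus $\mathcal B=\varnothing$. By Proposition 5, good states have no tight cycles.

Put the source at $0$, and write $\Delta_c$ for the Euclidean Laplacian. Quadratic polynomials satisfy $\Delta q=\frac34\Delta_cq$. So the condition $\operatorname{tr}A=\mu$ becomes $\Delta_cq_A=m$, where $m=2\mu/3$. Set
$$\lambda=\frac{\sqrt3}{2\pi}=\frac{mr^2}2,\qquad \tilde w(x)=\frac m4(|x|^2-r^2)-\lambda\log\frac{|x|}r,\qquad w=\tilde w\,\mathbf 1_{|x|\le r}.$$
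Away from $0$ we have $\Delta_c\tilde w=m$. The function $\tilde w$ vanishes on the circle $|x|=r$ and is positive elsewhere.

**Step 1: bounds.**

Assume $\varepsilon<1$ and fix $R>r+1$. For now, allow topplings only in $U_n=\{|x|<R\sqrt n\}$, and let $u_n$ count the topplings at each vertex. By the least action principle [FLP], $u_n$ is the least nonnegative integer function supported in $U_n$ that satisfies $\Delta u_n+n\delta_0\le\eta$ on $U_n$. The final heights are bounded, so $\Delta u_n+n\delta_0$ is uniformly bounded on $U_n$.

There is a potential kernel $\mathfrak a$ with $\Delta\mathfrak a=\delta_0$ and $\mathfrak a(x)=\lambda\log(1+|x|)+O(1)$. To obtain it, take a multiple of the potential kernel of the triangular sublattice containing $0$ [LL, Theorem 4.4.4], and extend it by averaging over neighbours.

The function $u_n+n(\mathfrak a-\lambda\log\sqrt n)$ has bounded Laplacian on $U_n$ and boundary values $O(n)$. Since $\Delta|x|^2=3$, the maximum principle gives
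$$\frac{u_n(x)}n=-\lambda\log\frac{1+|x|}{\sqrt n}+O(1)\quad\text{on }U_n. \tag{5}$$

Let $\overline u(x)$ and $\underline u(x)$ be the upper and lower limits of $u_n(x_n)/n$ as $n\to\infty$ and $x_n/\sqrt n\to x$. They are upper and lower semicontinuous, respectively. By (5), both differ from $w$ by a bounded amount. Comparison with $C((R\sqrt n+1)^2-|x|^2)$ on the annulus $R\sqrt n/2<|x|<R\sqrt n$ shows that both vanish on $|x|=R$.

**Step 2: two inequalities.** Let $0<|x_0|<R$ and let $f$ be smooth near $x_0$.

*(i) If $\underline u-f$ has a local minimum at $x_0$, then $\Delta_cf(x_0)\le m$.*

Otherwise we can lower the Hessian and find a quadratic polynomial $Q$, with Hessian a rational $z\in\Pi$, such that $\underline u-Q$ has a strict local minimum at $x_0$. Let $\varphi$ be the potential of a good $z$-state. For suitable $a_n\in N$, the rescalings of $\varphi+\langle a_n,\cdot\rangle$ converge locally uniformly to $Q$, up to a constant. The change of background in §5.1 has linear growth, so it does not affect this limit.

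Along a subsequence, the minimum points of $u_n-\varphi-\langle a_n,\cdot\rangle$ over a small macroscopic ball about $\sqrt n\,x_0$ stay away from the boundary of the ball. Lemma 3 then gives a tight cycle, a contradiction.

*(ii) If $\overline u-f$ has a local maximum at $x_0$ and $\overline u(x_0)>0$, then $\Delta_cf(x_0)\ge m$.*

Otherwise $\overline u-Q$ has a strict local maximum at $x_0$ for some quadratic polynomial $Q$ with $\Delta_cQ<m$. By Theorem A, and after adding integer linear functions, there are integer functions $g_n$ with $\Delta g_n\le\eta$ whose rescalings converge to $Q$, up to a constant.

Let $M$ be the set of maximum points of $u_n-g_n$ over a small macroscopic ball. Along a subsequence, $M$ lies in the interior of the ball and $u_n>0$ on $M$. Then $\Delta(u_n-\mathbf 1_M)\le\Delta g_n\le\eta$ on $M$, and $\Delta(u_n-\mathbf 1_M)\le\Delta u_n$ elsewhere. This contradicts least action.

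**Step 3: the limit is $w$.**

Let $b(x)=\log|x|+|x|^2$. Then $\Delta_cb>0$ away from $0$, and $b\to-\infty$ at $0$.

Suppose $\overline u>w$ somewhere. For small $t>0$, the function $\overline u-w+tb$ attains its maximum over $0<|x|\le R$ at a point $x_0$ where $\overline u>w\ge0$. In particular $|x_0|<R$. This contradicts (ii), with $f=\tilde w-tb$ if $|x_0|\le r$ and $f=-tb$ otherwise.

Suppose $\underline u<w$ somewhere. For small $t>0$, the function $\underline u-w-tb$ attains its minimum at a point where $w>0$. This contradicts (i), with $f=\tilde w+tb$.

So the rescaled $u_n$ converge to $w$, uniformly away from $0$.

**Step 4: the shape.**

The convergence, together with (5) near the source, shows that $u_n>0$ on $\{|x|\le(r-\varepsilon)\sqrt n\}$ for large $n$.

Now let $x_0$ be a vertex with $|x_0|\ge(r+\varepsilon)\sqrt n$, and let $o$ be the centre of a hexagon containing $x_0$. The function
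$$g(x)=\tfrac13(|x-o|^2-1)$$
is nonnegative and integer-valued on the honeycomb. It vanishes at $x_0$, and $\Delta g=1\le\eta$.

On the ball of radius $\varepsilon\sqrt n/2$ about $x_0$ we have $u_n=o(n)$, uniformly in $x_0$. So $g>u_n$ near the boundary of this ball. Replacing $u_n$ by $\min(u_n,g)$ inside the ball preserves the least action inequality. Hence $u_n(x_0)=0$.

In particular no chip leaves $U_n$, so the restricted stabilization is the true one. ∎
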